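\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\sE}{\mathsf E}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\bI}{\mathbf I}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}

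\begin{document}

\title[Lebesgue measure of code tree fractals]{Lebesgue measure of random affine code tree fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that non-degenerate random affine code tree fractals in $\R^d$, $d\ge2$, with Zariski dense linear parts and no exact overlaps almost surely have positive Lebesgue measure whenever the zero of the pressure exceeds $d$. The translations are fixed, and neither a separation condition nor the bound $\frac12$ on the norms is needed. Ordinary self-affine sets are a special case.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $f_i(x)=T_ix+a_i$, $i=1,\dots,M$, be invertible affine contractions of $\R^d$. Falconer \cite{F} showed that, for almost every choice of the translations, the attractor has Hausdorff dimension $\min\{d,\alpha_0\}$, where $\alpha_0$ is the zero of the singular value pressure. He assumed that $\|T_i\|<\frac13$, and Solomyak \cite{S} relaxed the bound to $\frac12$. The inequality $\alpha_0>d$ is equivalent to $\sum_i|\det T_i|>1$. In this range, and under the same bound on the norms, Jordan, Pollicott and Simon \cite{JPS} proved that the attractor has positive Lebesgue measure for almost all translations.

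J\"arvenp\"a\"a, J\"arvenp\"a\"a, K\"aenm\"aki, Koivusalo, Stenflo and Suomala \cite{JJKKSS} carried Falconer's theorem over to random code tree fractals with necks. This class contains the random homogeneous and $V$-variable fractals of \cite{BHS}. They worked in the plane and assumed independence between neck levels, and these restrictions were removed in \cite{JJLS,JJWW}. All of these theorems omit a null set of translations which they do not identify. They therefore say nothing about a given construction.

Much more is now known about the dimension of a given deterministic set. Following Hochman \cite{Ho}, the expected formula was proved under irreducibility and separation assumptions in the plane \cite{BHR,HR}. Li, Pan and Zhang \cite{LPZ} recently treated Zariski dense linear parts in all dimensions. On the line, separation has been replaced by the absence of exact overlaps \cite{O,KK}, and Rapaport \cite{R} has done the same for diagonal systems. Full dimension does not give positive measure, however. Here the closest results concern measures on one-dimensional spaces. Kittle \cite{Ki} gave a criterion for the absolute continuity of Furstenberg measures on the projective line, and the preprint \cite{Bar} develops his idea down to the natural entropy threshold. Projections of planar self-affine measures are considered in \cite{ARW}.

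We prove that, in every dimension $d\ge2$, a random code tree fractal with $\alpha_0>d$ and no exact overlaps almost surely has positive Lebesgue measure. We assume independence between neck levels, an exponential moment for the neck length, Zariski density of the linear parts and two mild non-degeneracy conditions. The norms may be arbitrarily close to one, and distinct cylinders may approach each other arbitrarily fast. We are not aware of a published result of this kind even for a single iterated function system.

The proof turns on whether a typical point of the fractal determines the Oseledets flag of its coding. We show that it determines either every subspace of the flag or none of them. In the first case, the entropy is at most the rate of volume contraction. In the second case, the cylinders through a point cross each other, which leads to absolute continuity.

Several ingredients come from earlier work. The question whether the point determines the flag is central in the planar work of Hochman and Rapaport \cite{HR}. Our formula for information is a variant of the Ledrappier--Young formula \cite{LY,BK,Fe}. We use Kaimanovich's ray approximation \cite{Ka} and two consequences of Bourgain's sum-product theorem \cite{Bo,He,BD}. The passage from matrix products to products of scalars follows Bourgain and Dyatlov \cite{BD} and Li \cite{Li}. The use of crossing cylinders to obtain orthogonality is in the spirit of Tsujii \cite{Ts,AGT}.

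Section~\ref{preli} describes the model and the facts about random matrices that we use. In section~\ref{info} we compute the information carried by small boxes. Sections~\ref{flags} and \ref{small} establish the dichotomy described above. The main results are in section~\ref{volume}: Theorem~\ref{main} gives positive measure, Corollary~\ref{det} is its deterministic case, and Theorem~\ref{ac} gives absolute continuity of measures. Example~\ref{interior} shows that the interior may nevertheless be empty.

\section{Preliminaries}\label{preli}

Let $d\ge2$ and let $\Lambda$ be a standard Borel space. To each $\lambda\in\Lambda$ we attach, measurably, invertible affine maps $f_i^\lambda=T_i^\lambda+a_i^\lambda$ of $\R^d$, $i=1,\dots,M_\lambda$. We assume that $\|T_i^\lambda\|\le\overline\sigma<1$ and that the translations are bounded. Fix a closed ball $B$ centred at the origin such that every map sends $B$, and every larger concentric ball, into itself.

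Let $\lambda_1,\lambda_2,\dots$ be independent and identically distributed. We call this sequence the environment and denote its $\sigma$-algebra by $\cE$. For a word $w=(i_1,\dots,i_n)$ with $i_t\le M_{\lambda_t}$, let $f_w=f_{i_1}^{\lambda_1}\circ\dots\circ f_{i_n}^{\lambda_n}$, and let $T_w$ be its linear part. The attractor is
\[
A=\bigcap_{n\ge1}\bigcup_{|w|=n}f_w(B).
\]
There are \emph{no exact overlaps} if, almost surely, distinct words of equal length give distinct maps.

We also attach to each $\lambda$ a positive probability vector $(p_i^\lambda)$, and write $p_w$ for the weight of a word. Throughout, we assume that
\begin{equation}\label{moment}
\ell(\lambda_1):=\max_i\log\bigl(\|(T_i^{\lambda_1})^{-1}\|/p_i^{\lambda_1}\bigr)
\text{ has a finite exponential moment.}
\end{equation}

\begin{remark}\label{codetree}
Consider a random code tree in the sense of \cite{JJKKSS}, with bounded translations and singular values in $[\underline\sigma,\overline\sigma]\subset(0,1)$. All subtrees rooted at a neck level are equal, so composing the maps between two consecutive necks gives one iterated function system. Suppose that these pieces of the tree are independent and identically distributed, and that the first neck level $N_1$ has an exponential moment. Then the code tree fractal is the set $A$ above, and \eqref{moment} holds for uniform weights. This covers random $V$-variable fractals. The pressure at $d$ equals $\E\log\sum_i|\det T_i^{\lambda_1}|/\E N_1$. Thus $\alpha_0>d$ if and only if
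\begin{equation}\label{super}
\E\log\sum_i|\det T_i^{\lambda_1}|>0.
\end{equation}
\end{remark}

Let $\omega_t=(\lambda_t,i_t)$, $t\in\mathbb Z$, be independent letters, where $i_t$ has law $p^{\lambda_t}$ given $\lambda_t$. Let $\sigma$ be the shift. The letters with $t\le0$ form the past, the others form the future, and $\cF_t$ is generated by $\cE$ and the letters up to time $t$. Put $g_n=f_{\omega_1}\circ\dots\circ f_{\omega_n}$, let $A_n$ be its linear part, and set
\[
X=\lim_{n\to\infty}g_n(0),\qquad h=\lim_{n\to\infty}\tfrac1nH(g_n\mid\cE),\qquad \chi=-\E\log|\det T_{\omega_1}|.
\]
The conditional law $\mu$ of $X$ given $\cE$ is a random measure on $A$. If there are no exact overlaps, then $h=H(i_1\mid\lambda_1)$.

The following assumptions, which do not depend on the weights, are in force from now on.
\begin{itemize}
\item[(A1)] The support of the law of $T_{\omega_1}$ generates a Zariski dense subgroup of $GL_d(\R)$.
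\item[(A2)] With positive probability, two of the matrices $T_i^{\lambda_1}$ are not scalar multiples of each other.
\item[(A3)] No point of $\R^d$ is almost surely fixed by $f_{\omega_1}$.
\end{itemize}

The letters $c$ and $C$ denote positive constants which may change from line to line. An event holds with high probability if its probability tends to one. For random variables, $o(n)$ refers to convergence in probability. We use the following standard facts; see \cite{BL,BQ}, and \cite{FK} for the reducible case of (R3).
\begin{itemize}
\item[(R1)] The Lyapunov exponents $0<\chi_1<\dots<\chi_d$ of $A_n^{-1}$ are simple, and their sum is $\chi$. Let $E_k$ be the Oseledets lines, so that $A_n^{-1}E_k=E_k\circ\sigma^n$. The space $F_k=E_1+\dots+E_k$ depends only on the future, and $V_k=E_{k+1}+\dots+E_d$ only on the past. There is $c_0>0$ such that, with high probability, $F_k$ is within $e^{-c_0n}$ of a subspace depending only on $\omega_1,\dots,\omega_n$.
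\item[(R2)] The probability that $F_k$ or $V_k$ makes an angle at most $r$ with a given subspace of complementary dimension is at most $Cr^{c_0}$. Let $S$ be the product of $n$ independent copies of one of $T_{\omega_1}^{\pm1}$ and $(T_{\omega_1}^*)^{\pm1}$, acting on an exterior power of $\R^d$. Then $P(|\langle v',Sv\rangle|\le r|Sv|)\le Cr^{c_0}$ for all unit vectors $v,v'$ and all $r\ge e^{-n}$.
\item[(R3)] Let $S_n$ be a product of $n$ independent identically distributed invertible matrices, where $\log\|S_1^{\pm1}\|$ have exponential moments. Suppose that the top exponent has the same value $a$ on every non-zero invariant subspace. Then for each $\eta>0$ there is $c>0$ such that $P(|\log|S_nv|-an|>\eta n)\le e^{-cn}$ for all large $n$, uniformly over unit vectors $v$.
\end{itemize}

For an affine map $b$ of $\R^d$ and a finite string $u$ of letters, put $b_u=T_u^{-1}(b\circ f_u)$. Then $f_u^{-1}\circ(\Id+b)\circ f_u=\Id+b_u$. We fix a norm on the space of affine maps.

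\begin{lemma}\label{basic}
\textup{(a)} None of $X,F_1,\dots,F_{d-1}$ is $\cE$-measurable.

\textup{(b)} Choose $k$ indices independently from $p^{\lambda_1}$. The support of the law of the resulting $k$-tuple of matrices generates a group whose Zariski closure contains $SL_d(\R)^k$.

\textup{(c)} For a string $u$ of independent letters, \textup{(R3)} applies to $b\mapsto b_u$ with $a=\chi_d$.
\end{lemma}

\begin{proof}
(a) The affine hull of the support of the law of $X$ is invariant, so it is $\R^d$ by (A1) and (A3). Likewise, the support of the law of $F_k$ is Zariski dense in the Grassmannian. If $X$ or $F_k$ were $\cE$-measurable, all the maps $f_i^{\lambda_1}$ would agree on $X\circ\sigma$ or on $F_k\circ\sigma$. These are independent of $\lambda_1$, so (A2) would fail.

(b) The group contains the elements $(T,\dots,T)$, and elements $(\Id,\dots,T^{-1}T',\dots,\Id)$ with $T^{-1}T'$ not a scalar. Its Zariski closure therefore meets each factor in a non-central normal subgroup of $GL_d(\R)$.

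(c) Let $G$ be the Zariski closure of the group generated by the support of the law of $f_{\omega_1}$. The translations in $G$ form an invariant subspace. If it were trivial, the element of $G$ with linear part $2\Id$ would be central, and its fixed point would contradict (A3). Thus $G$ contains all translations. A non-zero invariant space of affine maps contains $b(\cdot+v)-b$ together with $b$, so it contains all constant maps. These have exponent $\chi_d$. Finally, $\|b_u\|\le C\|T_u^{-1}\|\|b\|$.
\end{proof}

For a discrete variable $U$, let $\bI(U\mid\mathcal A)=-\log P(U\mid\mathcal A)$ be its information. Its mean is $H(U\mid\mathcal A)$, and it obeys the chain rule. Mutual information is denoted by $I$. If $\mathcal A\subset\mathcal A'$ and $\mathcal U$ is an $\mathcal A$-measurable finite set, Markov's inequality gives
\begin{equation}\label{markov}
\begin{aligned}
P\bigl(\bI(U\mid\mathcal A')>\bI(U\mid\mathcal A)+K\bigr)&\le e^{-K},\\
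P\bigl(U\in\mathcal U,\ \bI(U\mid\mathcal A)>\log\#\mathcal U+K\bigr)&\le e^{-K}.
\end{aligned}
\end{equation}

For a vector $U$, let $[U]_s$ be the dyadic cube containing $U$ with side in $(e^{-s}/2,e^{-s}]$. We use the same notation on a Grassmannian, after embedding it in a Euclidean space. For an ellipsoid $\sE=Q^{1/2}B(0,1)$, let $[U]_\sE$ be the unit lattice cube containing $Q^{-1/2}U$, and let $N_\sE$ be an independent Gaussian vector with covariance $Q$. Then
\begin{equation}\label{gauss}
|I(U;U+N_\sE)-H([U]_\sE)|\le C,
\end{equation}
because $H([U]_\sE\mid U+N_\sE)$ and $I(U;U+N_\sE\mid[U]_\sE)$ are bounded in terms of the dimension. Enlarging $\sE$ adds independent noise, so it decreases the information that $U+N_\sE$ carries.

\section{Information at exponential scales}\label{info}

Fix $1\le j<d$. The space $F_j$ is the graph of a linear map $Z$ from $V_j^\perp\cong\R^d/V_j$ to $V_j$. Using orthonormal bases which depend on the past, we regard $Z$ as a matrix. By (R2), $\E\log^+|Z|<\infty$. The chart $Z\mapsto F_j$ is Lipschitz with an absolute constant, and its inverse is smooth near $F_j$.

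Let $Y$ be either $X$ or $(X,Z)$. Then $Y=G_t(Y\circ\sigma^t)$, where $G_t$ is an $\cF_t$-measurable affine map with linear part $L_t(x,z)=(A_tx,A_tzA_t^{-1})$. The Oseledets lines of $L_t^{-1}$ are the $E_k$ and, if $Z$ is present, the lines $E_{ab}$ with $a\le j<b$. The line $E_{ab}$ consists of the maps sending $E_a$ to $E_b$ and the other $E_i$, $i\le j$, to zero. Its exponent is $\chi_{ab}=\chi_b-\chi_a$. We write $\beta$ for an index of either kind.

A set $S$ of indices is \emph{initial} if it consists of $1,\dots,k$ for some $k\ge0$, together with all pairs for which $\chi_{ab}$ is below some threshold. In this case $W_S=\sum_{\beta\notin S}E_\beta$ depends only on the past. Put $Y_S=Y\bmod W_S$ and $\kappa(S)=I(i_1;Y_S\mid\cF_0)$. Given $\cF_t$, the variables $Y_S$ and $Y_S\circ\sigma^t$ determine each other. Hence
\begin{equation}\label{additive}
I(i_1,\dots,i_n;Y_S\mid\cF_0)=n\kappa(S).
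\end{equation}
For initial sets $S\subset S'$ we have $\kappa(S)\le\kappa(S')$. Letting $n\to\infty$ in \eqref{additive} gives
\begin{equation}\label{equality}
\kappa(S)=\kappa(S')\iff Y_{S'}\text{ is measurable with respect to }(Y_S,\cF_0).
\end{equation}
Write $\kappa_k=\kappa(\{1,\dots,k\})$, $\kappa=\kappa_d$ and $\gamma_k=(\kappa_k-\kappa_{k-1})/\chi_k$.

\begin{lemma}\label{count}
Let $S(t)$ be a step function on $[\eps,b]\subset[0,\infty)$ whose values are initial sets, and let $\eta>0$. Put $m=\lceil\eps n\rceil$ and $N=\lfloor bn\rfloor$. There are $\delta>0$ and events $\Omega_n$ of high probability with the following property. Fix the environment, the letters up to time $m$ and a point $y$. Consider the words $(i_{m+1},\dots,i_N)$ which occur in some $\omega\in\Omega_n$ having these data and satisfying
\begin{equation}\label{close}
\dist(G_t^{-1}y-Y\circ\sigma^t,\,W_{S(t/n)}\circ\sigma^t)\le\delta\quad\text{for }m\le t<N.
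\end{equation}
Their total weight is at most $\exp(\eta n-n\int_\eps^b\kappa(S(t))\,dt)$.
\end{lemma}

\begin{proof}
For each initial $S$, approximate the conditional law of $i_1$ given $(Y_S,\cF_0)$ by one which is continuous in $Y_S$, and mix it with a small multiple of $p^{\lambda_1}$. This gives $\cF_0$-measurable probability vectors $q_S(\cdot\mid y)$, depending continuously on $y\bmod W_S$. By dominated convergence, we can arrange that for small $\delta$ the function
\[
\psi_S=\inf\bigl\{\log(q_S(i_1\mid y)/p_{i_1}^{\lambda_1})\bigm|\dist(y-Y,W_S)\le\delta\bigr\}
\]
has mean greater than $\kappa(S)-\eta/(2b)$. Let $\Omega_n$ be the event that
\[
\sum_{m\le t<N}\psi_{S(t/n)}\circ\sigma^t\ge n\int_\eps^b\kappa(S(t))\,dt-\eta n.
\]
It has high probability by Birkhoff's theorem. The products $q_w=\prod_t(q_{S(t/n)}\circ\sigma^t)(i_{t+1}\mid G_t^{-1}y)$ sum to one over all words $w$. For the words in question, $\log(q_w/p_w)$ is at least the right-hand side above.
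\end{proof}

\begin{proposition}\label{LY}
Let $r_\beta\ge0$ be such that $S(t)=\{\beta\mid\chi_\beta t<r_\beta\}$ is initial for all $t>0$. Let $\eps\ge0$, $m=\lceil\eps n\rceil$ and
\[
\mathsf R_n=\Bigl\{\sum y_\beta\Bigm|y_\beta\in E_\beta,\ |y_\beta|\le e^{-r_\beta n}\Bigr\}.
\]
Let $\sE_n\supset B(0,e^{-Cn})$ be $\cF_m$-measurable ellipsoids with $e^{-o(n)}\mathsf R_n\subset\sE_n\subset e^{o(n)}\mathsf R_n$. Then
\[
\frac1n\bI([Y]_{\sE_n}\mid\cF_m)\to\Theta:=\int_\eps^\infty\kappa(S(t))\,dt\quad\text{in }L^1.
\]
\end{proposition}

\begin{proof}
Fix a large $b$ and a small $\eta$. Consider the integers $t\le bn$ for which $t/n$ is at least $\eta$ away from all the numbers $r_\beta/\chi_\beta$. By Oseledets' theorem, with high probability the following holds for all of them: the ellipsoid $L_t^{-1}\sE_n$ is exponentially small modulo $W_{S(t/n)}\circ\sigma^t$, and it contains an exponentially large ball of this subspace.

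Apply Lemma~\ref{count}, with $S(t)$ replaced by $\emptyset$ at the excluded times and with $y$ any point of a given cell. We find that, on an event of high probability, each cell has conditional probability at most $e^{-(\Theta-C\eta)n}$. Thus $\bI([Y]_{\sE_n}\mid\cF_m)\ge\Theta n-o(n)$. Since information is non-negative, it remains to bound its mean by $\Theta n+o(n)$.

Let $N=\lfloor bn\rfloor$ and $Y^*=Y+N_{\sE_n}$. By \eqref{gauss} and the chain rule, the mean equals
\[
\sum_{m\le t<N}I(i_{t+1};Y^*\mid\cF_t)+I(Y;Y^*\mid\cF_N)+O(1).
\]
The second term is at most $C\,\E\log(2+e^{Cn}\|L_N\||Y\circ\sigma^N|)$. This is $o(n)$ for large $b$, since $\frac1N\log\|L_N\|$ converges in $L^1$ to a negative number.

If $Y$ is observed with Gaussian noise of size $K$ along $W_S$, the information about $i_1$ tends to $\kappa(S)$ as $K\to\infty$. By stationarity and the first paragraph, the $t$-th term of the sum is therefore at most $\kappa(S(t/n))+o(1)$, uniformly over the times which were not excluded. Every term is at most $\E\ell(\lambda_1)$. Letting $\eta\to0$ finishes the proof.
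\end{proof}

If $Y=X$ and $r_1/\chi_1\ge\dots\ge r_d/\chi_d\ge\eps$, then
\begin{equation}\label{linear}
\Theta=\sum_k\gamma_kr_k-\eps\kappa.
\end{equation}
Increasing one $r_k$ by $\delta$ increases $\Theta$ by at most $\delta$. Hence $0\le\gamma_k\le1$ and $\kappa\le\chi$.

Suppose that $\eps>0$. By (R1), with high probability $E_\beta$ is within $e^{-c_0\eps n/2}$ of an $\cF_m$-measurable line. Take an ellipsoid in the space of $X$ or of $Z$ with semi-axis $e^{-rn}$ along this line and all other semi-axes $e^{-(r+\delta)n}$. If $\delta<c_0\eps/2$, it is comparable with the corresponding box $\mathsf R_n$. We call its cells \emph{tubes along $E_\beta$}.

A \emph{copy} of $\omega$ is obtained by resampling the future from its conditional law given $(X,\cE)$ and taking an independent past. It has the same law as $\omega$. Several copies are always taken to be conditionally independent.

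\begin{lemma}\label{copies}
Let $0<\eps<1/\chi_d$ and $m=\lceil\eps n\rceil$. Then
\begin{equation}\label{cheap}
I(i_1,\dots,i_m;X\mid[X]_n,\cE)=o(n).
\end{equation}
Let $\cH_m$ be generated by the $\sigma$-algebras $\cF_m$ of $\omega$ and of a fixed number of copies. If $U_n$ is discrete and measurable with respect to $(X,\cF_m)$, then
\[
\bI(U_n\mid[X]_n,\cH_m)=\bI(U_n\mid[X]_n,\cF_m)+o(n).
\]
\end{lemma}

\begin{proof}
By \eqref{additive}, the left-hand side of \eqref{cheap} is $m\kappa-H([X]_n\mid\cF_0)+H([X]_n\mid\cF_m)$. This is $o(n)$ by \eqref{linear}. The words $w^a$ of length $m$ of $\omega$ and its copies are independent given $(X,\cE)$. Therefore
\[
I(U_n;\cH_m\mid[X]_n,\cF_m)\le\sum_aI(w^a;X\mid[X]_n,\cE)=o(n).
\]
The left-hand side is the mean of the difference of the two informations. Its negative part has bounded mean by \eqref{markov}.
\end{proof}

\section{Flags determined by the point}\label{flags}

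We say that $F_j$ is \emph{determined} if it is measurable with respect to $(X,\cE)$. The exponents are \emph{non-resonant} if
\begin{equation}\label{NR}
\text{the numbers }(\chi_b-\chi_a)/\chi_k,\text{ where }a<b\text{ and }1\le k\le d,\text{ are distinct.}
\end{equation}
In this case the graph of a determined $F_j$ over $X$ has a tangent direction, from which the neighbouring subspaces can be read.

\begin{proposition}\label{propagate}
Assume \eqref{NR}. If one of $F_1,\dots,F_{d-1}$ is determined, then all of them are.
\end{proposition}

\begin{proof}
Let $F_j$ be determined and let $Y=(X,Z)$. Enumerate the pairs as $\beta_1,\beta_2,\dots$ by increasing exponent, and put
\[
\Delta(k,l)=\kappa(\{1,\dots,k,\beta_1,\dots,\beta_l\})-\kappa_k.
\]
This is non-decreasing in $l$. By \eqref{equality}, there is $k_l\in\{0,\dots,d\}$ such that $\Delta(k,l)=0$ exactly when $k\ge k_l$. By Lemma~\ref{basic}(a), $k_l\ge1$ for the largest $l$. With the convention $\chi_0=0$, the number $\theta=\min_l\chi_{\beta_l}/\chi_{k_l}$ is thus finite. By \eqref{NR}, it is attained at a unique index $l^*$.

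Fix $0<\eps<1/\chi_d$ and $\theta'\in(\theta,2\theta)$ very close to $\theta$. Take $r_k=1$ for all $k$. Applying Proposition~\ref{LY} to $(X,Z)$ and to $X$, we see that the information of a $Z$-cell given $([X]_n,\cF_m)$ is
\[
n\int_\eps^\infty\Delta(k(t),l(t))\,dt+o(n),
\]
where $k(t)=\#\{k\mid\chi_kt<1\}$ and $l(t)=\#\{l\mid\chi_{\beta_l}t<r_{\beta_l}\}$.

First let all $r_{\beta_l}$ equal $\theta'$. For $t$ slightly larger than $1/\chi_{k_{l^*}}$ we have $k(t)<k_{l^*}$ and $l(t)\ge l^*$, so the integral is positive. Next let $r_{\beta_{l^*}}=\theta$, keeping the other values. The $Z$-cell is now a tube $U$ along $E_{\beta_{l^*}}$. Since $r_{\beta_l}\le\chi_{\beta_l}/\chi_{k_l}$ for every $l$, we have $k(t)\ge k_{l(t)}$ whenever $l(t)\ge1$, so the integral vanishes. Let $U'$ be the corresponding tube for a copy $\omega'$. By Lemma~\ref{copies},
\begin{equation}\label{twotubes}
\bI([Z]_{\theta'n}\mid[X]_n,\cH_m)=cn+o(n),\qquad\bI(U,U'\mid[X]_n,\cH_m)=o(n).
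\end{equation}

Write $\beta_{l^*}=(a,b)$, and regard $E_{ab}$ as a line in the tangent space $\operatorname{Hom}(F_j,\R^d/F_j)$ of the Grassmannian. As a subset of the Grassmannian, $U$ contains $F_j$ and has diameter $O(e^{-\theta n})$. Since $\theta'<2\theta$, in any smooth chart it lies within $O(e^{-\theta'n})$ of a segment whose direction tends to $E_{ab}$. Here the constants are random but independent of $n$. On the event that $E_{ab}(\omega)\ne E_{ab}(\omega')$, the number of cells $[Z]_{\theta'n}$ meeting $U\cap U'$ is therefore bounded in probability. By \eqref{markov} and \eqref{twotubes}, this event is null.

The line $E_{ab}$ determines its kernel $\sum_{i\le j,\,i\ne a}E_i$ and its image $F_j+E_b$. So these spaces agree for $\omega$ and $\omega'$. A $k$-dimensional space defined by $\omega'$ is independent of the past of $\omega$, and hence is transversal to $V_k(\omega)$ by (R2). The only sum of $k$ of the lines $E_i(\omega)$ with this property is $F_k(\omega)$. The two spaces are thus $F_{j-1}$ and $F_{j+1}$. As they agree for two copies, they are determined. Induction completes the proof.
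\end{proof}

We next use Bourgain's projection theorem \cite{Bo} in the form given by He \cite[Theorem 1]{He}. Let $N_r$ denote the covering number at scale $r$.

\begin{theorem}\label{bourgain}
Given $0<\gamma<d$ and $c>0$, there is $\eps_1>0$ such that the following holds for small $r$. Let $K\subset B$ satisfy $N_r(K)\ge r^{-\gamma+\eps_1}$ and $N_r(K\cap B(x,\rho))\le r^{-\eps_1}\rho^cN_r(K)$ for all $x$ and all $\rho\ge r$. Let $\pi$ be the orthogonal projection onto a random line which, for each $\rho\ge r$, is within angle $\rho$ of any given hyperplane with probability at most $r^{-\eps_1}\rho^c$. Then, with probability at least $1-r^{\eps_1}$, we have $N_r(\pi K')\ge r^{-\gamma/d-\eps_1}$ for all $K'\subset K$ with $N_r(K')\ge r^{\eps_1}N_r(K)$.
\end{theorem}

\begin{proposition}\label{full}
If none of $F_1,\dots,F_{d-1}$ is determined, then $\kappa=\chi$.
\end{proposition}

\begin{proof}
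Let $W$ be the span of the support of the conditional law of $E_1$ given $(X,\cE)$. The space $T_{\omega_1}^{-1}W$ contains $E_1\circ\sigma$, and is a function of $\omega_1$, $X\circ\sigma$ and the shifted environment. Since $\omega_1$ is independent of the later letters, it contains $W\circ\sigma$. By stationarity the two spaces are equal. As the spectrum is simple, $W$ is a sum of Oseledets lines. It depends only on the future, so by the transversality argument above it is some $F_k$. This $F_k$ is determined, whence $k=d$. Consequently, for $d$ copies, the lines $E_1$ are linearly independent on an event $\mathcal G$ of positive probability.

Let $\gamma=\sum_k\gamma_k$. It is positive by \eqref{equality} and Lemma~\ref{basic}(a). Fix $0<\eps<1/\chi_d$ and a small $\delta$. Let $U_a$ be the tube along $E_1$ of the $a$-th copy, of length $e^{-n}$ and width $e^{-(1+\delta)n}$. By \eqref{linear} and Lemma~\ref{copies},
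\begin{align*}
\bI([X]_{(1+\delta)n}\mid[X]_n,\cH_m)&=\gamma\delta n+o(n),\\
\bI([X]_{(1+\delta)n}\mid U_a,[X]_n,\cH_m)&=\gamma_1\delta n+o(n).
\end{align*}
When the axes of the $d$ tubes form a basis, let $x_1,\dots,x_d$ be the coordinates of $X$ in this basis at resolution $e^{-(1+\delta)n}$. On $\mathcal G$, and given $([X]_n,\cH_m)$, the variables $U_a$ and $(x_b)_{b\ne a}$ determine each other up to a number of choices which is bounded in probability. So do $[X]_{(1+\delta)n}$ and $(x_1,\dots,x_d)$. The chain rule and \eqref{markov} show that the information of $(x_1,\dots,x_d)$ is at least the sum of the informations of $x_a$ given $(x_b)_{b\ne a}$, up to $o(n)$. Hence $\gamma\ge d\gamma_1$.

Suppose that $\gamma<d$, and let $\eta>0$ be small. By \eqref{linear}, $\bI([X]_{tn}\mid\cE)=\gamma tn+o(n)$ for each $t>0$. Let $K$ be the union of the cubes at scale $r=e^{-n}$ whose ancestors at the scales $r^t$, $t\in\{1\}\cup(\eta\mathbb N\cap(0,1))$, have $\mu$-measure between $r^{\gamma t+\eta}$ and $r^{\gamma t-\eta}$. With high probability $\mu(K)>\frac34$, and then $K\cap B$ satisfies the hypotheses of Theorem~\ref{bourgain}.

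Let $\pi$ be the projection onto $V_1^\perp$. It is independent of $\cE$, and satisfies the remaining hypothesis by (R2). Proposition~\ref{LY} with $(r_k)=(1,0,\dots,0)$ shows that, with high probability, a subset $K'$ of $K$ with $\mu(K')\ge\frac12$ has $N_r(\pi K')\le r^{-\gamma_1-\eta}$. Since $N_r(K')\ge cr^{2\eta}N_r(K)$, Theorem~\ref{bourgain} gives $\gamma_1>\gamma/d$. This is a contradiction. Thus every $\gamma_k$ equals one, and $\kappa=\chi$.
\end{proof}

\section{Overlaps at small scales}\label{small}

This section takes the place of a separation condition. Its aim is the following result.

\begin{proposition}\label{poisson}
If $F_1,\dots,F_{d-1}$ are all determined, then $h\le\kappa$.
\end{proposition}

We assume the hypothesis throughout the section. Let $F=F_1$, let $Y=(X,Z)$ with $j=1$, and let $\nu$ be the conditional law of $(X,F)$ given $\cE$.

The idea is as follows. If $h>\kappa$, then exponentially many values of $g_n$ are compatible with the same point $X$. They are close to each other, and we have no lower bound for their distances. We show that $\nu$ is sparse in the $X$-direction at every scale, however small. Conjugation by a random word turns a small perturbation of the identity into a random translation with Fourier decay, and a sparse measure is nearly singular to such a translate. Nearby maps can therefore be told apart after all.

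\begin{lemma}\label{sparse}
There are $c_1,K>0$ such that, for all large $s$,
\[
H([X]_{s+K}\mid[X]_s,[F]_{s+K},\cE)\le(d-c_1)K.
\]
\end{lemma}

\begin{proof}
Let $w=(i_1,\dots,i_{\lceil\eps n\rceil})$ with $\eps$ small. By Proposition~\ref{LY} with all $r_k=0$, and by Lemma~\ref{basic}(a), we have $I(w;[Z]_n\mid\cF_0)\ge cn$ for large $n$. Replacing $[Z]_n$ by $[F]_n$ changes this by $o(n)$. On the other hand, $I(w;[F]_n\mid[X]_n,\cE)=o(n)$ by \eqref{cheap}, because $F$ is determined. It follows that $I([X]_n;[F]_n\mid\cE)\ge cn-o(n)$. Thus, for some $c'>0$ and all large $n$,
\begin{equation}\label{deficit}
H([X]_n\mid[F]_n,\cE)\le(d-c')n.
\end{equation}
We have to transfer this deficit to a bounded window at an arbitrary scale.

Choose $\eps_0>0$ smaller than $\chi_2-\chi_1$ and $\log(1/\overline\sigma)$. Define a norm depending on the past by $\|z\|_\omega^2=\sum_{t\ge0}e^{2\eps_0t}|L_t(\sigma^{-t}\omega)z|^2$, and put
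\[
\sE=\{e^{2K}|x|^2+\|z\|_\omega^2\le e^{-2s}\},\qquad\sE'=\{|x|^2+\|z\|_\omega^2\le e^{-2s}\}.
\]
Let $\sE_t=(L_t^{-1}\sE)\circ\sigma^{-t}$, and define $\sE_t'$ likewise. The choice of norm gives $e^{\eps_0}\sE_t\subset\sE_{t+1}$. Hence
\begin{equation}\label{nested}
\sE_t\subset\sE_t'\subset\sE_{t+K'},\qquad K'=\lceil K/\eps_0\rceil.
\end{equation}
Let $J_\omega(\sE)=I(Y;Y+N_\sE)$ and $J_\omega^1(\sE)=I(i_1;Y+N_\sE)$, both computed under $P(\cdot\mid\cF_0)(\omega)$. By \eqref{gauss}, the difference $J_\omega(\sE)-J_\omega(\sE')$ is, up to $O(1)$, the entropy of $[X]_{s+K}$ given $[Y]_{\sE'}$. In particular, it is at most $dK+C$. Let $\Psi$ be its mean. With probability tending to one as $K\to\infty$, uniformly in $s$, the cell $[F]_{s+K}$ meets boundedly many of the $Z$-cells of $\sE'$. The entropy in the lemma is therefore at most $\Psi+o(K)$.

Let $M$ be large and $s>M$. Let $t^*$ be the first time at which $\|A_t^{-1}\|>e^{s-M}$. This is a bounded stopping time. The chain rule gives $\Psi=\Psi_1+\Psi_2$, where
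\begin{align*}
\Psi_1&=\E\sum_{0\le t<t^*}\bigl(J^1_{\sigma^t\omega}(L_t^{-1}\sE)-J^1_{\sigma^t\omega}(L_t^{-1}\sE')\bigr),\\
\Psi_2&=\E\bigl(J_{\sigma^{t^*}\omega}(L_{t^*}^{-1}\sE)-J_{\sigma^{t^*}\omega}(L_{t^*}^{-1}\sE')\bigr).
\end{align*}

By stationarity, $\Psi_1$ is the expected total length of the intervals $(J^1_\omega(\sE_t'),J^1_\omega(\sE_t)]$, over those $t$ for which $t<t^*(\sigma^{-t}\omega)$. By \eqref{nested}, they overlap at most $K'$ times. Their right endpoints are at most the information about $i_1$ in $X$, because $F$ is determined. Their left endpoints are at least the information about $i_1$ in $X+N_{B(0,e^{-M})}$. The means of these two quantities differ by a number $\eta_M$ which tends to zero as $M\to\infty$. Thus $\Psi_1\le K'\eta_M$.

To estimate $\Psi_2$, let $\pi_v$ be the orthogonal projection along a line $v$, and put
\[
\Gamma(v)=H([X]_{M+K}\mid[\pi_vX]_{M+K},[F]_{M+K},\cE)\le M+K+C.
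\]
Let $v^*=V_{d-1}\circ\sigma^{t^*}$. Almost surely $t^*/s\to1/\chi_d$, and all other exponents of $L_t^{-1}$ are smaller than $\chi_d$. So, with high probability as $s\to\infty$, the ellipsoid $L_{t^*}^{-1}\sE'$ has size at most $e^{-M-K}$ modulo $v^*$. Given a cell of this ellipsoid, revealing $[X\circ\sigma^{t^*}]_{M+K}$ then costs at most $\Gamma(v^*)+C$, on average over the later letters. The longest $X$-axis of the ellipsoid is at least $e^{-M}$, so at most $Ce^{(d-1)K}$ cells of $L_{t^*}^{-1}\sE$ remain possible. Hence, for large $s$,
\[
\Psi_2\le(d-1)K+\E\Gamma(v^*)+C.
\]

The quantity $\log\|A_t^{-1}(\sigma^{-t}\omega)\|$ increases by at least $\log(1/\overline\sigma)$ at each step. If $t^*(\sigma^{-t}\omega)=t$, it lies in an interval of length $\ell(\lambda_0)$ which does not depend on $t$. By stationarity, the law of $\sigma^{t^*}\omega$ therefore has density at most $C(1+\ell(\lambda_0))$ with respect to $P$. By (R2), there is $\delta>0$, independent of $s$, $M$ and $K$, such that unit vectors along $d$ independent samples $v_a$ of $v^*$ have determinant at least $\delta$ in modulus with probability at least $1-c'/(2d)$. For such lines, the chain rule in the basis $(v_a)$ and \eqref{deficit} give $\sum_a\Gamma(v_a)\le(d-c')(M+K)+C$. Averaging over the samples, we obtain
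\[
\Psi\le K'\eta_M+(d-1)K+\Bigl(1-\frac{c'}{2d}\Bigr)(M+K)+C.
\]
Choose first $M$ and then $K$ large.
\end{proof}

We shall use Bourgain's exponential sum estimate \cite{Bo} in the form of \cite[Proposition 3.2]{BD}.

\begin{theorem}\label{sums}
For each $c>0$ there are $k\in\mathbb N$ and $\eps_2>0$ with the following property. Let $|R|\ge1$, and let $\nu_1,\dots,\nu_k$ be measures on $[1,2]$ of mass at most one. Suppose that they give mass at most $Cr^c$ to every interval of length $r\ge|R|^{-1}$. Then
\[
\Bigl|\int e^{\mathrm iRx_1\cdots x_k}\,d\nu_1\cdots d\nu_k\Bigr|\le C'|R|^{-\eps_2},
\]
where $C'$ depends only on $c$ and $C$.
\end{theorem}

Fix $k$ corresponding to $c=c_0/12$, and put $k'=2k+2$. Affine maps act on pairs consisting of a point and a direction. Radon--Nikodym derivatives refer to absolutely continuous parts.

\begin{lemma}\label{singular}
There are $c_2,c_3>0$ with the following property. For all large $m$ and all $0<r\le e^{-(k'\chi_d+1)m}$ there is an $\cE$-measurable set $\cT_r$ with $P((X,F)\in\cT_r)\ge c_2$ such that
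\[
\E_u\int_{\cT_r}\Bigl(\frac{d(f_u^{-1}\tau f_u)\nu}{d\nu}\Bigr)^{1/2}d\nu\le e^{-c_3m}
\]
for every affine map $\tau$ with $m^{-3}r\le\|\tau-\Id\|\le mr$. Here $u$ is a string of $k'm$ random letters independent of $\omega$.
\end{lemma}

\begin{proof}
Let $\rho=e^{-s}=re^{k'\chi_dm}$, so that $s\ge m$. Let
\[
\delta=\tfrac18\min\{1,\log(1/\overline\sigma),\chi_d-\chi_{d-1}\},
\]
and put $L=K\lfloor\delta m/K\rfloor$ and $\rho'=\rho e^{-L}$. Summing Lemma~\ref{sparse} over consecutive windows gives
\[
H([X]_{s+L}\mid[X]_s,[F]_{s+L},\cE)\le(d-c_1)L.
\]
Let $\cT_r$ be the union of the cells $[X]_{s+L}\times[F]_{s+L}$ on which the corresponding information is at most $(d-c_1/2)L$. Markov's inequality gives $c_2$. Over each $F$-cell, $\cT_r$ occupies a proportion at most $Ce^{-c_1L/2}$ of any cube of side $\rho$.

\emph{Non-concentration of coefficients.} Let $Q$ be the inverse linear part of a random string of length $m$, and let $e,e'$ be unit vectors. We claim that, for $y\ne0$ and $e^{-m/2}\le t\le1$,
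\begin{equation}\label{nonconc}
P\bigl(\langle e',Qe\rangle/y\in[1,1+t]\bigr)\le Ct^{c_0/12}.
\end{equation}
Split $Q$ into two halves to write the coefficient as $\langle v',v\rangle$, with $v$ and $v'$ independent. Take two independent samples of each. By the Cauchy--Schwarz inequality, all four coefficients lie in the interval with probability at least the fourth power of the left-hand side of \eqref{nonconc}. In that case, after normalizing the four vectors,
\[
\bigl|\bigl\langle v_1',\ \langle v_2',v_2\rangle v_1-\langle v_2',v_1\rangle v_2\bigr\rangle\bigr|\le3t.
\]
The second vector in this scalar product has length at least $|\langle v_2',v_2\rangle|\sin\sphericalangle(v_1,v_2)$. Thus one of these two factors, or the normalized scalar product, is at most $(3t)^{1/3}$. Now (R2) gives \eqref{nonconc}.

\emph{Reduction to a translation.} Let $b=\tau-\Id$ and let $\eta>0$ be small. Split $u$ into blocks of length $m$. Call the first block $u_0$, and let $S_0,Q_1,S_1,\dots,Q_k,S_k$ be the inverse linear parts of the others, in this order. Let $v=b_{u_0}(0)$. Let $\|S_i\|\langle e_i',\cdot\rangle e_i$ be the best rank one approximation of $S_i$, and put $x_i=\langle e_i',Q_ie_{i-1}\rangle$. By (R2), (R3) and Lemma~\ref{basic}(c), the following conditions hold outside an event of probability $e^{-cm}$:
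\begin{itemize}
\item the inverse linear parts of all blocks have norm at most $e^{(\chi_d+\eta)m}$;
\item $\|b_{u_0}\|/\|b\|$, $\|S_i\|$ and $|x_i|$ are at least $e^{(\chi_d-\eta)m}$;
\item the second singular value of each $S_i$ is at most $e^{(\chi_{d-1}+\eta)m}$;
\item $|\langle e_0',v\rangle|\ge e^{-\eta m}|v|$.
\end{itemize}
The linear part of $b_{u_0}$ has norm at most $C\overline\sigma^m\|T_{u_0}^{-1}\|\|b\|$, which is negligible compared with $|v|$. Replacing $b_{u_0}$ by $v$ and each $S_i$ by its rank one approximation gives
\begin{equation}\label{translation}
\|b_u-z\|\le\rho',\qquad z=\Bigl(\prod_i\|S_i\|\Bigr)\langle e_0',v\rangle\,x_1\cdots x_k\,e_k.
\end{equation}
Let $\zeta$ be the law of $z$ restricted to the event above, and put $\eta'=c_1/(4d)$. We claim that
\begin{equation}\label{decay}
|\widehat\zeta(\xi)|\le e^{-cm}\quad\text{if }e^{\eta'L}\le\rho|\xi|\le e^L.
\end{equation}
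By (R3), we may discard the event $|\langle\xi,e_k\rangle|<e^{-\eta m}|\xi|$. Given $u_0$ and the $S_i$, the restricted law of $(x_1,\dots,x_k)$ is a product measure. Split each factor according to the sign and dyadic size of $x_i$. This produces $O(m^k)$ integrals as in Theorem~\ref{sums}, with $|R|=\rho|\xi|e^{O(\eta m)}$. For small $\eta$, we have $e^{\eta'L/2}\le|R|\le e^{2L}$. The hypothesis of that theorem is \eqref{nonconc}, and \eqref{decay} follows.

\emph{Conclusion.} For an $F$-cell $D$ at scale $\rho'$, let $D^+$ be its $C\rho'$-neighbourhood. With $J$ running over the cubes at scale $\rho'$, put
\begin{align*}
\phi_D&=\rho'^{-d/2}\sum_{J\times D\subset\cT_r}\nu(J\times D)^{1/2}\mathbf 1_J,\\
\psi_D(x)&=\rho'^{-d/2}\nu(B(x,C\rho')\times D^+)^{1/2}.
\end{align*}
Both $\sum_D\|\phi_D\|_2^2$ and $\sum_D\|\psi_D\|_2^2$ are bounded. Apply the Cauchy--Schwarz inequality on each cell and use \eqref{translation}. This bounds the integral in the lemma by $C\sum_D\int\phi_D(x)\psi_D(x-z-y)\,dx$, for every $|y|\le\rho'$.

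Choose a kernel $\varphi\ge0$ with bounded integral such that $\varphi\ge\rho'^{-d}$ on $B(0,\rho')$ and $\widehat\varphi$ is supported in $B(0,1/\rho')$. The expectation in the lemma is at most
\[
e^{-cm}+C\sum_D\langle\phi_D,\psi_D*\zeta*\varphi\rangle.
\]
By Plancherel's theorem and \eqref{decay}, the frequencies with $\rho|\xi|\ge e^{\eta'L}$ contribute at most $Ce^{-cm}$. The $L^2$-norm of $\widehat\phi_D$ on the remaining frequencies is at most a constant times the $L^2$-norm of the averages of $\phi_D$ over balls of radius $\rho e^{-\eta'L}$. The support of $\phi_D$ occupies a proportion at most $Ce^{-c_1L/4}$ of such a ball. So this norm is at most $Ce^{-c_1L/8}\|\phi_D\|_2$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{poisson}]
For $0<r\le1$, a maximal separated set for a left-invariant Riemannian metric gives a partition $\mathcal P_r$ of the affine group with two properties. Elements $g,g'$ of the same atom satisfy $\|g^{-1}g'-\Id\|\le r$. For $R\ge2$, every left translate of $\{\tau\mid\|\tau^{\pm1}\|\le R\}$ meets at most $(R/r)^C$ atoms.

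\emph{Step 1: clusters.} Let $\cD_n$ be the atom of $\mathcal P_1$ containing $g_n$. Let $(e_k)$ be an orthonormal basis adapted to the flag $(F_k)$. Let $\tilde g_n$ be the affine map which sends $0$ to $X$ and multiplies $e_k$ by $e^{-\chi_kn}$. It is a function of $(X,\cE)$. By Oseledets' theorem, $g_n^{-1}\tilde g_n$ has norm and absolute determinant $e^{o(n)}$, and hence so does its inverse. The informations of functions of a word of length $n$, divided by $n$, are uniformly integrable. Therefore $H(\cD_n\mid X,\cE)=o(n)$, and \eqref{additive} gives $H(\cD_n\mid\cE)\le\kappa n+o(n)$.

Conversely, if $y=g'(0)$ with $g'\in\cD_n$, then $|g_t^{-1}y-X\circ\sigma^t|\le C\overline\sigma^{n-t}$. So Lemma~\ref{count} gives the reverse inequality. Thus both $H(\cD_n\mid\cE)$ and $I(\cD_n;X\mid\cE)$ equal $\kappa n+o(n)$.

Fix $\eps>0$, and put $m=\lceil\eps n\rceil$, $N=n+k'm$, $g=g_n$ and $u=(\omega_{n+1},\dots,\omega_N)$. Let $\cC$ be the atom of $\mathcal P_r$ containing $g$, where $r=e^{-(k'\chi_d+2)m}$. With high probability, $(\cC,u)$ determines $\cD_N$ up to boundedly many choices. Hence $I(\cC,u;X\mid\cE)\ge\kappa N-o(n)$, while $I(g,u;X\mid\cE)\le\kappa N$. Also $H(\cC\mid\cD_n)\le Cm$. It follows that
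\begin{equation}\label{cluster}
I(g;X\mid\cC,u,\cE)=o(n),\qquad H(g\mid\cC,\cE)\ge(h-\kappa-C\eps)n-o(n),
\end{equation}
with $C$ independent of $\eps$. It suffices to prove that $H(g\mid\cC,\cE)=o(n)$.

\emph{Step 2: a tree.} Let $\sfp$ be the law of $g$ given $(\cC,\cE)$, and let $\sfq$ be its law given $(\cC,\cE,u,X)$. Note that $\sfp$ is a function of the first $n$ letters. Put $\varrho=\sfq/\sfp$. By \eqref{cluster}, $\E\log\varrho(g)=o(n)$.

Fix a point $g_0$ in each atom, and embed the atom in $\R^{d^2+d}$ by $g'\mapsto g_0^{-1}g'$. Use the maximum norm there, so that distances are comparable with $\|g'^{-1}g''-\Id\|$. Translate the dyadic grid by an independent uniform vector in the unit cube. Let $D_j$ be the cube of side $2^{-j}$ containing $g$, and put
\[
p_j=\frac{\sfp(D_{j+1})}{\sfp(D_j)},\qquad q_j=\frac{\sfq(D_{j+1})}{\sfq(D_j)},\qquad W_j=\mathbf 1_{\{p_j\le1/2\}}\log\frac1{p_j}.
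\]
We have $\sum_jW_j\le-\log\sfp(g)\le\sum_{t\le n}\ell(\lambda_t)$. Hence events of probability $o(1)$ contribute $o(n)$ to $\E\sum_jW_j$. In the entropy of a probability vector, an entry larger than $\frac12$ contributes at most a constant times the sum of the other contributions. So
\begin{equation}\label{minority}
H(g\mid\cC,\cE)\le C\,\E\sum_jW_j+C.
\end{equation}
Let $\phi(x)=\log x-1+1/x\ge0$. The chain rule for relative entropy gives $\E\sum_j\phi(q_j/p_j)\le\E\log\varrho(g)$. If $p_j\le\frac12$ and $q_j\ge\frac34$, then $\phi(q_j/p_j)\ge cW_j$. Consequently
\begin{equation}\label{decoded}
\E\sum_jW_j\mathbf 1_{\{q_j\ge3/4\}}=o(n).
\end{equation}

Call the grid good if $\dist(g,\partial D_{j+1})\ge n^{-2}2^{-j}$ whenever $W_j>0$. We claim that this has high probability. For $l\ge0$, let $r_l$ be the least radius of a closed ball about $g$ with $\sfp$-measure at least $2^{-l}$. These radii do not depend on the grid, and with high probability at most $Cn$ of them are positive. If $W_j>0$, choose $l$ with $\sfp(D_j)/2<2^{-l}\le\sfp(D_j)$. Then $0<r_l\le2^{-j}$ and $\dist(g,\partial D_{j+1})\le r_l$. The probability that the grid is not good is therefore at most
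\[
o(1)+Cn\sup_{r>0}\sum_{2^{-j}\ge r}\min\{2^jr,n^{-2}\}\le o(1)+Cn^{-1}\log n.
\]

\emph{Step 3: telling the branches apart.} Choose $\eta>0$ with $2\eta<c_3\eps/4$. Call $g'$ heavy if $\varrho(g')>e^{\eta n}$. With high probability $g$ is not heavy. Given $(\cC,\cE,u,X)$ and the grid, the $\sfq$-proportion of heavy points in $D_j$ is a martingale, and $\sfp(D_j)/\sfq(D_j)$ is a supermartingale. By the maximal inequality, with high probability we have, for all $j$,
\begin{equation}\label{regular}
\varrho(g)\le e^{\eta n},\quad\sfq(\text{heavy points of }D_j)\le\tfrac18\sfq(D_j),\quad\sfp(D_j)\le e^{\eta n}\sfq(D_j).
\end{equation}

Condition on the first $n$ letters and on a good grid, and let $W_j>0$. The points $g'\in\cC\cap D_j\setminus D_{j+1}$ are at distance between $n^{-2}2^{-j}$ and $2^{-j}$ from $g$. In particular $2^{-j}\le Cn^2r$. So Lemma~\ref{singular} applies to every $\tau=g^{-1}g'$ with the same set $\cT_{2^{-j}}$.

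Since $F$ is determined, observing $X$ is the same as observing $(X,F)=gf_u((X,F)\circ\sigma^N)$. By Bayes' formula, $\varrho(g')/\varrho(g)$ is the derivative appearing in Lemma~\ref{singular}, for the environment after time $N$ and evaluated at $(X,F)\circ\sigma^N$. That lemma and Markov's inequality show that, with conditional probability at least $c_2/2$,
\[
\sum_{g'\in D_j\setminus D_{j+1}}\sfp(g')\bigl(\varrho(g')/\varrho(g)\bigr)^{1/2}\le e^{-c_3m/2}\sfp(D_j).
\]
If neither $g$ nor $g'$ is heavy, then $\varrho(g')\le e^{\eta n}(\varrho(g')/\varrho(g))^{1/2}$. When \eqref{regular} also holds, we conclude that
\[
1-q_j\le\tfrac18+e^{2\eta n-c_3m/2}\le\tfrac14.
\]
The left-hand side of \eqref{decoded} is thus at least $\frac{c_2}2\E\sum_jW_j-o(n)$. By \eqref{minority}, $H(g\mid\cC,\cE)=o(n)$.
\end{proof}

\section{Lebesgue measure of random code tree fractals}\label{volume}

We now come to the main result. By Remark~\ref{codetree}, condition \eqref{super} says that the zero of the pressure exceeds $d$.

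\begin{theorem}\label{main}
Let $d\ge2$. Assume \textup{(A1)--(A3)}, and assume \eqref{moment} for the uniform weights. If there are no exact overlaps and $\E\log\sum_i|\det T_i^{\lambda_1}|>0$, then $\mathcal L^d(A)>0$ almost surely.
\end{theorem}

When $\Lambda$ is a single point, (A2) follows from (A1), and we obtain the following statement.

\begin{corollary}\label{det}
Let $f_i=T_i+a_i$, $i=1,\dots,M$, be invertible affine contractions of $\R^d$, $d\ge2$, with no common fixed point and no exact overlaps. If the $T_i$ generate a Zariski dense subgroup of $GL_d(\R)$ and $\sum_i|\det T_i|>1$, then the attractor has positive Lebesgue measure.
\end{corollary}

We deduce Theorem~\ref{main} from a result about measures, in which exact overlaps are allowed.

\begin{theorem}\label{ac}
Assume \textup{(A1)--(A3)}, \eqref{moment} and \eqref{NR}. If $h>\chi$, then there is $q>1$ such that $\mu$ almost surely has a density in $L^q(\R^d)$.
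\end{theorem}

\begin{proof}
We have $h>\chi\ge\kappa$. By Propositions~\ref{propagate} and \ref{poisson}, none of $F_1,\dots,F_{d-1}$ is determined. Proposition~\ref{full} gives $\kappa=\chi$. Let $Y=(X,Z)$ with $j=d-1$, and let $\kappa'$ be the value of $\kappa(S)$ for the set of all indices. By \eqref{equality}, $\kappa'>\chi$.

\emph{Step 1: counting cylinders.} Let $\delta=(\chi_d-\chi_{d-1})/3$ and $a=\delta/(8\chi_d)$, and let $\eta>0$ be small. We apply Lemma~\ref{count} on $[0,1]$ to two step functions. The first equals $\{1,\dots,d\}$ on $[0,1-\eta]$ and $\emptyset$ afterwards. The second is the same, except that on $[0,a]$ it is the set of all indices. Let $\Omega_n$ be the intersection of the two resulting events with the event that
\begin{gather*}
|\det A_n|\ge e^{-(\chi+\eta)n},\qquad\|A_n^{-1}\|\le e^{(\chi_d+\eta)n},\qquad|Z|\le n,\\
\|A_n^{-1}|_{F_{d-1}}\|\le e^{(\chi_{d-1}+\delta)n},\qquad\max_{t\le an}\|L_t^{-1}\|\le e^{\delta n/4}.
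\end{gather*}
Given $\cF_0$, let $G$ be the set of words of length $n$ which occur in $\Omega_n$ with positive probability. Its weight tends to one in probability.

Let $B'$ be the $2$-neighbourhood of $B$. If $x\in g_n(B')$, then $|g_t^{-1}x-X\circ\sigma^t|\le C\overline\sigma^{n-t}$. The first step function therefore gives
\begin{equation}\label{space}
\sum_{w\in G}p_w|\det T_w|^{-1}\mathbf 1_{f_w(B')}\le e^{C\eta n}.
\end{equation}

Let $\Gamma_w$ be the cone $\{\xi\mid|(T_w^*)^{-1}\xi|\le e^{(\chi_d-\delta)n}|\xi|\}$. Let $\Gamma_w'\subset\Gamma_w$ be defined with half this bound, and let $\Theta_w=(T_w^*)^{-1}(\R^d\setminus\Gamma_w')$. Suppose that $\omega\in\Omega_n$ begins with $w$. For unit vectors $\xi\in\Theta_w$ and $e\in F_{d-1}$,
\[
|\langle\xi,e\rangle|\le|T_w^*\xi||T_w^{-1}e|\le2e^{-\delta n}.
\]
Partition $\R^d\setminus\{0\}$ into symmetric cones $\Sigma$ of angular size comparable to $e^{-\delta n}$. Write $w\sim\Sigma$ if $w\in G$ and $\Theta_w$ meets $\Sigma$. Each word is related to boundedly many cones. If $w\sim\Sigma$, then the hyperplane orthogonal to a fixed vector of $\Sigma$ has chart coordinate $z_\Sigma$ within $e^{-\delta n/2}$ of $Z$. For $x\in f_w(B')$, the point $y=(x,z_\Sigma)$ thus satisfies \eqref{close} for the second step function. Hence
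\begin{equation}\label{phase}
\sum_{w\sim\Sigma}p_w|\det T_w|^{-1}\mathbf 1_{f_w(B')}\le e^{C\eta n-a(\kappa'-\chi)n}.
\end{equation}

We also claim that, with high probability,
\begin{equation}\label{badcone}
\sup_{\xi\ne0}\sum_{w\in G,\ \xi\in\Gamma_w}p_w\le e^{-cn},
\end{equation}
where $c$ does not depend on $\eta$. Suppose that $\xi\in\Gamma_{w^1}\cap\dots\cap\Gamma_{w^d}$, with all $w^b\in G$. Expand the alternating tensor $\mathsf v\in(\R^d)^{\otimes d}$ in an orthonormal basis containing $\xi/|\xi|$. This gives
\[
|((T_{w^1}^*)^{-1}\otimes\dots\otimes(T_{w^d}^*)^{-1})\mathsf v|\le e^{(d\chi_d-\delta/2)n}.
\]
For $d$ words chosen independently in a common random environment, the tensor product action is irreducible by Lemma~\ref{basic}(b), and its top exponent is $d\chi_d$. By (R3), the last inequality has exponentially small probability. This bounds the mean of the $d$-th power of the left-hand side of \eqref{badcone}, and the claim follows.

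\emph{Step 2: an $L^2$ estimate.} Let affine maps act on densities by push-forward, and put $\cM=\sum_{|w|=n}p_wf_w$ and $\cM_G=\sum_{w\in G}p_wf_w$. Let $0\le\psi\le1$ be smooth, supported in $B'$ and equal to one on the $1$-neighbourhood of $B$. For any set $G'$ of words, the pointwise Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Bigl\|\sum_{G'}p_wf_w(\psi\phi_w)\Bigr\|_2^2\le\Bigl\|\sum_{G'}\frac{p_w\mathbf 1_{f_w(B')}}{|\det T_w|}\Bigr\|_\infty\sum_{G'}p_w\|\phi_w\|_2^2.
\end{equation}
Let $\Pi_\Gamma$ be the Fourier projection onto a cone $\Gamma$, and let $\Pi_w=\sum_{\Sigma:\,w\sim\Sigma}\Pi_\Sigma$. The operator $\Pi_{\Gamma_w'}\psi(1-\Pi_{\Gamma_w})$ is Hilbert--Schmidt, since $\widehat\psi$ decays rapidly and the two cones involved are separated. The map $f_w$ sends frequencies outside $\Gamma_w'$ into $\Theta_w$. Up to a compact operator, $\cM_G\psi$ therefore equals
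\[
\sum_{w\in G}p_wf_w\psi\Pi_{\Gamma_w}+\sum_{w\in G}p_w\Pi_wf_w\psi(1-\Pi_{\Gamma_w}).
\]
The square of the norm of the first sum is at most $e^{C\eta n-cn}$, by \eqref{CS}, \eqref{space} and \eqref{badcone}. For the second sum we use the orthogonality of the $\Pi_\Sigma$, and then \eqref{CS} and \eqref{phase}. This gives the bound $Ce^{C\eta n-a(\kappa'-\chi)n}$. Fix $\eta$ so small that both bounds decay exponentially.

Let $K_r$, $0<r<1$, be convolution with a smooth even probability density, rescaled to be supported in $B(0,r)$. Composition with $1-K_r$ sends a compact operator to zero in norm as $r\to0$. So, with high probability,
\[
\limsup_{r\to0}\|\cM_G(1-K_r)\|_{L^2(B)\to L^2}\le e^{-cn}.
\]

\emph{Step 3: interpolation.} The same operator has norm at most $2$ on $L^1$. Let $R$ be a large constant and let $1/q=1-R/(2n)$. By the Riesz--Thorin theorem, the upper limit of its norm on $L^q$ is at most $2e^{-cR}$, with high probability. Every $f_w$ has norm
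\[
|\det T_w|^{-R/(2n)}\le\exp\Bigl(\frac{dR}{2n}\sum_{t\le n}\ell(\lambda_t)\Bigr)
\]
on $L^q$. By \eqref{moment}, the right-hand side has bounded second moment for large $n$. The words outside $G$ and the exceptional event thus contribute $o(1)$ to the expected norm. Choosing $R$, then $n$ and then $r$, we obtain
\[
\E\|\cM(1-K_r)\|_{L^q(B)\to L^q}\le\tfrac12.
\]
Hence $\E\|\cM\phi\|_q\le\frac12\|\phi\|_q+C$ for every probability density $\phi$ on $B$.

The operators $\cM_1,\cM_2,\dots$ associated with successive blocks of the environment are independent copies of $\cM$. If $\phi$ is the uniform density on $B$, then $\E\|\cM_1\cdots\cM_k\phi\|_q$ is bounded in $k$. These densities converge weakly to $\mu$. Fatou's lemma and weak compactness in $L^q$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $p_i^\lambda$ proportional to $|\det T_i^\lambda|$. Then \eqref{moment} still holds. We group the levels into blocks of length $N$, and perturb the weights to obtain \eqref{NR}. Grouping does not change $A$ and creates no exact overlaps. It preserves (A1), because the new group has finite index in the old one. It clearly preserves (A2), and it preserves (A3) by Lemma~\ref{basic}(a).

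For $|w|=N$, let $\bc_w\in\R^d$ be the vector of logarithms of the singular values of $T_w^{-1}$, in increasing order. For $\xi\in\R^d$, define
\[
\hat p_w=p_w\Bigl(1+\frac12\sum_{|w'|=N}p_{w'}\sign\langle\xi,\bc_w-\bc_{w'}\rangle\Bigr).
\]
This is a probability vector with $\frac12p_w\le\hat p_w\le\frac32p_w$. For large $N$, the corresponding quantities $\hat h$ and $\hat\chi$ satisfy
\[
\hat h-\hat\chi=\E\sum_w\hat p_w\log\frac{|\det T_w|}{\hat p_w}\ge N\,\E\log\sum_i|\det T_i^{\lambda_1}|-\log\tfrac32>0.
\]

Let $\mathbf x$ and $\hat{\mathbf x}$ be the vectors of Lyapunov exponents of the original and the new system. Let $S$ be an exterior power of $T_w$ and let $v$ be a unit vector. Then $\|S\|/|Sv|\le C\max_e|S^*e|/|\langle S^*e,v\rangle|$, where $e$ runs over an orthonormal basis. By (R2) and \eqref{moment}, the mean of $\log(\|S\|/|Sv|)$ is bounded uniformly in $N$ and $v$. This is true under $p$, and hence under $\hat p$. The top exponent of a block system lies between $\inf_v\E\log|Sv|$ and $\E\log\|S\|$. Therefore $N\mathbf x$ and $\hat{\mathbf x}$ are within $O(1)$ of the means of $\bc_w$ under $p$ and $\hat p$. Thus
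\[
\hat{\mathbf x}=N\mathbf x+\tfrac14\E\bigl[(\bc_w-\bc_{w'})\sign\langle\xi,\bc_w-\bc_{w'}\rangle\bigr]+O(1),
\]
where $w$ and $w'$ are chosen independently from $p$ in a common random environment.

By Lemma~\ref{basic}(b), the pairs $(T_w,T_{w'})$ form a Zariski dense random walk on a reductive group with semisimple part $SL_d(\R)^2$. The Cartan projection of such a walk satisfies the central limit theorem with convergence of second moments, and the support of the limit law contains the Cartan subspace of the semisimple part \cite[Chapter 13]{BQ}. So $N^{-1/2}(\bc_w-\bc_{w'})$ converges to a centred Gaussian vector whose covariance $Q$ has range containing $H_0=\{y\mid\sum y_k=0\}$. Given $v\in H_0\setminus\{0\}$, choose $\xi$ with $Q\xi=v$. Then, for some $c>0$,
\[
\hat{\mathbf x}/N=\mathbf x+N^{-1/2}(cv+o(1)).
\]
After multiplying $\hat{\mathbf x}$ by a scalar, we may assume that the error term lies in $H_0$.

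Condition \eqref{NR} says that finitely many non-zero homogeneous quadratic polynomials do not vanish. None of them vanishes identically on $\mathbf x+H_0$, since this hyperplane misses the origin. Expand their restrictions to this hyperplane at $\mathbf x$, and choose $v$ at which none of the lowest order terms vanishes. Then $\hat{\mathbf x}$ satisfies \eqref{NR} for large $N$. By Theorem~\ref{ac}, the set $A$ almost surely carries an absolutely continuous probability measure.
\end{proof}

Positive measure cannot be replaced by non-empty interior, even in Corollary~\ref{det}. Self-similar sets in the plane with positive measure and empty interior were found in \cite{CJPPS}.

\begin{example}\label{interior}
Let $B_0$ be the closed ball of radius $\frac14$ about $(\frac12,\dots,\frac12)$, and let $k>1/\mathcal L^d(B_0)$. By \cite{Ti}, there are $S_1,\dots,S_k\in SL_d(\mathbb Z)$ which freely generate a Zariski dense subgroup of $SL_d(\R)$. For a large integer $N$, take all the maps
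\[
x\mapsto(2NS_i)^{-1}(x+b),\qquad b\in\mathbb Z^d,\quad1\le i\le k,
\]
which send $B_0$ into itself. The sum of their absolute determinants tends to $k\mathcal L^d(B_0)>1$ as $N\to\infty$. The linear part of a composition determines the indices $i$. For fixed $i$ the images of $B_0$ are disjoint, so the composition also determines the vectors $b$. There are thus no exact overlaps, and the attractor has positive measure by Corollary~\ref{det}. However, the inverse of any composition of $n$ maps sends $2^{-n}\mathbb Z^d$ into $\mathbb Z^d$, which misses $B_0$. The attractor therefore contains no dyadic rational point.
\end{example}

\begin{remark}\label{assumptions}
The threshold in Theorem~\ref{main} is sharp, since $\mathcal L^d(A)=0$ almost surely if the expectation in \eqref{super} is negative. We say nothing about the case of equality. Exact overlaps must be excluded in some form, as is seen by repeating a map, and without (A3) the attractor is a point. If the linear parts in Corollary~\ref{det} freely generate a semigroup, its conclusion holds for all translations without a common fixed point.

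Assumption (A2) follows from the condition in \cite[Theorem 5.1]{JJKKSS} that, with positive probability, no vector has parallel images under all the maps between two necks. It excludes models in which the flag is a function of the environment. Our argument does not cover those models, nor linear parts with a smaller Zariski closure.

Condition \eqref{NR} is used only in Proposition~\ref{propagate}. It always holds when $d=2$, and it is not a hypothesis of Theorem~\ref{main} or Corollary~\ref{det}. We have not removed it from Theorem~\ref{ac} when $d\ge3$.
\end{remark}

\end{document}
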